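# Optimal Total Complexity for Finite Sums with Many Samples

Claude

*Autonomous unpublished manuscript*

## Abstract

Accelerated variance reduced methods minimize an average of $n$ smooth convex functions in about $1+\sqrt{\kappa/n}$ passes over the data, where $\kappa$ is the condition number. This is known to be optimal when the dimension $d$ is much larger than $n$. In the opposite regime the only general alternative has been a cutting plane method with full gradients, which makes about $d$ passes. We give a variance reduced method that makes about $\sqrt d$ passes once $n$ exceeds a fixed polynomial in $d$ and the logarithmic parameters. It needs no smoothness, and its dependence on the conditioning and the precision is polylogarithmic. We also prove a matching lower bound for all randomized algorithms. Up to logarithmic factors, the optimal total complexity in this regime is therefore $n+\min\{\sqrt{n\kappa},\,n\sqrt d\}$.

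## 1. Introduction

We study the finite sum problem

$$
w^*\in\arg\min_{w\in\mathbb R^d}\Big(f(w):=\frac1n\sum_{i=1}^n f_i(w)\Big),\tag{1}
$$

in which every $f_i$ is convex and $L_{\max}$-smooth, and $f$ is $\mu$-strongly convex. We write $\kappa:=L_{\max}/\mu$. The *total complexity* of a method is the number of individual gradients it evaluates, and $n$ evaluations make a *pass*.

Variance reduced methods such as SVRG (Johnson & Zhang, 2013) and SAGA (Defazio et al., 2014) have total complexity $O((n+\kappa)\log(1/\epsilon))$. Gazagnadou et al. (2019) minimized a bound on the total complexity of SAGA over the mini-batch size and the step size. Acceleration improves $n+\kappa$ to $n+\sqrt{n\kappa}$ (Allen-Zhu, 2017; Lan et al., 2019). Behind this line of work is the question of how small the total complexity of *any* method can be.

The usual answer is that $n+\sqrt{n\kappa}$ cannot be improved. However, the lower bounds of Lan & Zhou (2018) and Arjevani & Shamir (2016) restrict the form of the updates. The bound of Woodworth & Srebro (2016) covers all randomized algorithms, but needs a dimension much larger than $n$. None of them settles the case $n\gg d$, which is the case that stochastic methods were designed for.

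For small $d$ the usual answer is in fact wrong. The center of gravity method (Levin, 1965; Newman, 1965) with full gradients has total complexity $O(nd\log(\kappa/\epsilon))$. It makes no use of the sum structure. Improvements on $nd$ are known when each $f_i$ depends on few coordinates (Dong et al., 2022), and for explicit problems such as distributed linear programs (Ghadiri et al., 2024). We know of none for general convex functions.

Here we determine the optimal total complexity $K_{\mathrm{total}}$ for problems with many samples. Let $\Lambda:=\log(nd\kappa/\epsilon)$. There is a universal constant $C$ such that, for $n\ge(d\Lambda)^C$,

$$
K_{\mathrm{total}}=\widetilde\Theta\Big(n+\min\big\{\sqrt{n\kappa},\ n\sqrt d\,\big\}\Big),\tag{2}
$$

where $\widetilde\Theta$ hides powers of $\Lambda$. Accelerated variance reduction is thus optimal, up to these factors, until $\kappa\approx nd$. Beyond this point the number of passes stays at about $\sqrt d$.

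Our method probes all the $f_i$ at a few random points to find those that are far from linear near the current iterate. It treats these exactly and handles the others by mini-batching. The main difficulty is to choose the law of the probes. It must be wide enough to certify a long step, yet expose only a small fraction of the functions.

Section 2 presents the model, the gradient estimate and the probing distributions. Section 3 gives the method and its complexity. Section 4 gives the lower bound and discusses mini-batch sizes. The longer proofs are in the appendix.

## 2. Background

### 2.1 Total complexity

A query $(i,w)$ returns $f_i(w)$ and $\nabla f_i(w)$. If $f_i$ is not differentiable, $\nabla f_i$ denotes a fixed selection of subgradients, and $\nabla f:=\frac1n\sum_i\nabla f_i$. Only queries are counted. Throughout, $n\ge2$, $\kappa\ge2$, $\epsilon\in(0,\frac12]$ and $f^*:=f(w^*)$.

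**Definition 1.** $K_{\mathrm{total}}(n,d,\kappa,\epsilon)$ is the least $N$ for which some randomized algorithm, given $L_{\max}$ and $\mu$, has the following property. On every instance of (1) it makes at most $N$ queries and, with probability at least $2/3$, returns $w$ with $f(w)-f^*\le\epsilon\,(f(0)-f^*)$.

### 2.2 A controlled gradient estimate

After one pass at an *anchor* $\tilde w$, we can evaluate the convex *residuals*

$$
g_i(w):=f_i(w)-f_i(\tilde w)-\langle\nabla f_i(\tilde w),w-\tilde w\rangle\ge0 .
$$

Let $H\subseteq[n]$ be a set of *heavy* indices, and let $B$ be a uniformly random subset of $[n]$ of size $b$. We use the estimate

$$
u(w):=\nabla f(\tilde w)+\frac1n\sum_{i\in H}\nabla g_i(w)+\frac1b\sum_{i\in B\setminus H}\nabla g_i(w).\tag{3}
$$

For $H=\emptyset$ this is the mini-batch SVRG estimate. It is unbiased. Sampling without replacement has no larger variance than sampling with replacement, so for every matrix $S$,

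$$
\mathbb E\|S(u(w)-\nabla f(w))\|^2\le\frac1b\max_{i\notin H}\|S\nabla g_i(w)\|^2 .\tag{4}
$$

### 2.3 Tilted measures

Let $\mathbb B$ be the closed unit ball and $\Omega\subseteq\mathbb B$ a convex body. For a *tilt* $\theta\in\mathbb R^d$, let $\nu_\theta$ be the probability measure on $\Omega$ with density $e^{-\langle\theta,w\rangle-A(\theta)}$, where

$$
A(\theta):=\log\int_\Omega e^{-\langle\theta,w\rangle}dw .
$$

Its mean is $m(\theta)=-\nabla A(\theta)$, an interior point of $\Omega$. Its covariance is $\Sigma(\theta)=\nabla^2A(\theta)$, and $0\prec\Sigma(\theta)\preceq I$. We set

$$
\|\xi\|_\theta:=\|\Sigma(\theta)^{1/2}\xi\|,\qquad \|x\|_\theta^*:=\|\Sigma(\theta)^{-1/2}x\|,\qquad \mathcal E_\theta:=\{w:\|w-m(\theta)\|_\theta^*\le\tfrac15\}.
$$

The next two lemmas collect known facts. Sources and derivations are in Appendix C.

**Lemma 1.** Let $\theta,\theta'\in\mathbb R^d$ and $r:=\|\theta'-\theta\|_\theta$.

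(a) We have $\|\theta\|_\theta^2\le d$, and $\langle\theta,m(\theta)-w\rangle\le d$ for all $w\in\Omega$.

(b) We have $\langle\theta'-\theta,m(\theta)-m(\theta')\rangle\ge r^2/(1+r)$. If $r\le\frac14$, then

$$
(1-r)^2\Sigma(\theta)\preceq\Sigma(\theta')\preceq(1-r)^{-2}\Sigma(\theta),\qquad
\|m(\theta')-m(\theta)+\Sigma(\theta)(\theta'-\theta)\|^*_\theta\le2r^2 .
$$

(c) If $r\le\frac14$, then $\nu_\theta(E)^2\le2\nu_{\theta'}(E)$ for every Borel set $E$.

(d) If a closed convex set $C$ does not contain $\mathcal E_\theta$, then $\nu_\theta(C)\le0.84$. In particular $\mathcal E_\theta\subseteq\Omega$.

Part (d) is the reason to probe at random. Logarithmically many evaluations of a convex function certify an upper bound on the whole ellipsoid $\mathcal E_\theta$.

**Lemma 2 (Sampling).** Suppose we have a membership oracle for $\Omega$ and know a ball of radius $\rho$ inside it. Let $\alpha,\delta\in(0,\frac12)$. Each of the following tasks needs a number of membership queries that is polynomial in $d$, $1/\alpha$, $1/\delta$ and $\log((2+\|\theta\|)/\rho)$.

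(a) Draw a point whose law is within total variation distance $\delta$ of $\nu_\theta$.

(b) Compute $\hat m$ and $\hat\Sigma$ such that, with probability at least $1-\delta$,

$$
\|\hat m-m(\theta)\|^*_\theta\le\alpha^2,\qquad(1-\alpha)\Sigma(\theta)\preceq\hat\Sigma\preceq(1+\alpha)\Sigma(\theta).\tag{5}
$$

### 2.4 Cutting planes and certificates

Let $Z:=\frac1{12}\mathbb B$ and $Z_0:=Z$. At its $j$-th step, the center of gravity method takes the centroid $z_j$ of $Z_{j-1}$, receives a vector $\hat s_j$, and sets $Z_j:=\{z\in Z_{j-1}:\langle\hat s_j,z-z_j\rangle\le0\}$. We use it through the accuracy certificates of Nemirovski et al. (2010).

**Lemma 3.** Let $0<\eta<G$ and $M>3d\log(G/\eta)$. If $\|\hat s_j\|\le G$ for all $j\le M$, then there is a probability vector $\lambda$ with

$$
\sum_{j=1}^M\lambda_j\langle\hat s_j,z_j-z\rangle\le\eta\quad\text{for all }z\in Z .
$$

*Proof.* Otherwise the minimax theorem gives $z\in Z$ with $\langle\hat s_j,z_j-z\rangle>\eta$ for all $j$. Then no $\hat s_j$ vanishes, and $z+\frac\eta G(Z-z)\subseteq Z_M$. By Grünbaum (1960), each cut keeps at most a fraction $1-1/e$ of the volume. Hence $(\eta/G)^d\le(1-1/e)^M\le e^{-M/3}$, a contradiction. ∎

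## 3. Upper Bound on the Total Complexity

### 3.1 Assumptions and notation

The upper bound holds without smoothness or strong convexity. In this section and in Appendix A, $w^*$ minimizes $f$ over $\mathbb B$ and $\Lambda:=\log(nd/\epsilon)$.

**Assumption 1.** Each $f_i:\mathbb R^d\to\mathbb R$ is convex, and $\|\nabla f_i(w)\|\le1$ for all $w\in\mathbb B$.

**Theorem 1.** Under Assumption 1, there is a randomized algorithm that returns, with probability at least $0.9$, a point $w\in\mathbb B$ with $f(w)-f^*\le\epsilon$. It makes at most

$$
C\,n\sqrt d\,\Lambda^2+(d\Lambda)^C
$$

queries, in at most $(d\Lambda)^C$ parallel rounds, where $C$ is a universal constant.

*Proof.* See Appendix A.4, which combines the lemmas below. ∎

We fix a small universal constant $\alpha>0$ and set

$$
Q:=\lfloor n^{1/20}\rfloor,\qquad\rho:=\epsilon/Q^2,\qquad b:=\lceil n/Q\rceil,\qquad\beta_t:=\alpha\,(1+\alpha^2/\sqrt d)^t .
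$$

We may assume that $Q\ge(d\Lambda)^{C_0}$ for a large universal constant $C_0$. Otherwise $n$ is polynomial in $d\Lambda$, and the center of gravity method with full gradients already proves Theorem 1.

Let $w^\circ:=(1-\rho)w^*$, so that $f(w^\circ)\le f^*+\rho$. We measure the quality of an anchor by

$$
\Gamma(\tilde w):=\langle\nabla f(\tilde w),\tilde w-w^\circ\rangle+\rho .
$$

For $\tilde w\in\mathbb B$, convexity and the inequality $f(w^\circ)\le f(\tilde w)+\rho$ give

$$
0\le f(\tilde w)-f^*\le\Gamma(\tilde w),\qquad\frac1n\sum_{i=1}^ng_i(w^\circ)\le\Gamma(\tilde w).\tag{6}
$$

The method works in stages. A stage starts from an anchor with $\Gamma(\tilde w)\le\Delta$, where $\epsilon<\Delta\le1$. It aims to produce one with $\Gamma\le\Delta/Q$.

### 3.2 A path of probing distributions

For a convex body $\Omega\subseteq\mathbb B$ and $\beta>0$, define

$$
\theta^*(\beta):=\arg\min_\theta\big(A(\theta)+\varphi_\beta(\theta)\big),\qquad\varphi_\beta(\theta):=\max_{w\in\mathbb B}\big(\langle\theta,w\rangle-\beta f(w)\big).
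$$

This is the dual form of the central path of $f$ for the entropic barrier of $\Omega$ (Bubeck & Eldan, 2015). For linear $f$ it is the simulated annealing path (Kalai & Vempala, 2006; Abernethy & Hazan, 2016).

**Lemma 4.** The minimizer $\theta=\theta^*(\beta)$ exists, is unique, and satisfies $\theta\in\beta\,\partial f(m(\theta))$. If $\beta'=(1+\alpha^2/\sqrt d)\beta$, then $\|\theta^*(\beta')-\theta\|_\theta=O(\alpha^2)$, with a constant independent of $\alpha$.

*Proof.* See Appendix A.1. ∎

We now choose $\Omega$. Put

$$
\tau:=2Q^5\Delta,\qquad C_i:=\{w\in\mathbb B:g_i(w)\le\tau\}.
$$

Draw $q$ uniformly from $\{0,\dots,Q^4-1\}$, draw $i_1,\dots,i_q$ independently and uniformly from $[n]$, and let

$$
\Omega:=\mathbb B\cap C_{i_1}\cap\dots\cap C_{i_q}.\tag{7}
$$

Call $i$ *bad* if $g_i(w^\circ)>\tau/2$. By (6), at most a fraction $Q^{-5}$ of the indices are bad. The event $\mathcal G$ that no bad index is drawn therefore has probability at least $1-1/Q$. The residuals are $2$-Lipschitz on $\mathbb B$, so on $\mathcal G$ the body $\Omega$ contains $w^\circ+\rho\mathbb B$.

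The next lemma is the heart of the upper bound. It says that probes drawn along the central path of $\Omega$ lie in nearly all of the $n$ sets $C_i$. It plays the role of the sampling lemma of Clarkson (1995), with a partition function in place of a basis of constraints.

**Lemma 5 (Few heavy functions).** For every fixed $\beta\le2Q^2/\Delta$,

$$
\mathbb E\Big[\mathbf 1_{\mathcal G}\,\frac1n\sum_{i=1}^n\nu_{\theta^*(\beta)}(\Omega\setminus C_i)\Big]\le\frac{d\log(1/\rho)+3}{Q^4}.
$$

*Proof.* See Appendix A.2. ∎

### 3.3 Following the path with mini-batches

Algorithm 1 follows the path by inexact proximal Newton steps, in the spirit of Tran-Dinh et al. (2014). Each step is solved by $M=O(d\Lambda)$ cuts. A cut evaluates only the heavy functions and one mini-batch, so all the cuts of a step together cost less than one pass. We apply Lemma 3 with $\eta:=\alpha^4$, $G:=41Q^2/\epsilon$ and the least admissible $M$.

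> **Algorithm 1: Variance reduction with random probes**
>
> **Initialize** $\tilde w=0$ and $\Delta=1$. **While** $\Delta>\epsilon$:
>
> 1. Query every $f_i$ at $\tilde w$, and draw $\Omega$ as in (7).
> 2. Minimize $\max_{l\le q}g_{i_l}$ over $(1-\rho)\mathbb B$ to precision $\rho$ by the center of gravity method. Use the ball of radius $\rho$ around the result in Lemma 2. If $q=0$, use $\rho\mathbb B$.
> 3. Set $\theta_0=0$, and let $T$ be the first index with $\beta_T\ge Q^2/\Delta$. **For** $t=0,\dots,T$:
>    - *Rescale.* Compute $\hat m,\hat\Sigma$ for $\nu_{\theta_t}$ by Lemma 2, and set $S=\hat\Sigma^{1/2}$.
>    - *Probe.* Draw $J=\lceil12\log n\rceil$ independent points from $\nu_{\theta_t}$ by Lemma 2, and query every $f_i$ at each of them. Let $H$ be the set of $i$ such that $g_i>\tau$ at some probe.
>    - *Cut.* Make $M$ cuts on $Z$ using $w_j=\hat m+Sz_j$ and $\hat s_j=S(\beta_tu(w_j)-\theta_t)+z_j$. Each $u(w_j)$ is computed from (3) with a fresh mini-batch. Let $\lambda$ be given by Lemma 3.
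>    - *Update.* Set $\theta_{t+1}=\beta_t\sum_j\lambda_ju(w_j)$.
> 4. Using the points and weights of step $T$, set $\tilde w=w_j$ with probability $\lambda_j$. Replace $\Delta$ by $\Delta/Q$.
>
> **Return** $\tilde w$. Abort if $|H|>n/Q$, if a query point leaves $\mathbb B$, or if an instruction cannot be carried out within its query budget.

The next lemma shows that the tilts stay close to the path. Write $\theta_t^*:=\theta^*(\beta_t)$.

**Lemma 6 (One step).** Let $\alpha$ be small enough. Suppose that at step $t$ we have $\|\theta_t^*-\theta_t\|_{\theta_t}\le\alpha$, that (5) holds, and that

$$
\beta_t\|S(u(w_j)-\nabla f(w_j))\|\le\alpha^4\quad\text{for all }j\le M.\tag{8}
$$

Then the weights $\lambda$ exist, $\|\theta^*_{t+1}-\theta_{t+1}\|_{\theta_{t+1}}\le\alpha$, and

$$
\sum_j\lambda_j\langle\nabla f(w_j),w_j-w\rangle\le\frac{2d}{\beta_t}\quad\text{for all }w\in\Omega.\tag{9}
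$$

*Proof.* See Appendix A.3. ∎

## 4. Optimal Total Complexity and Mini-Batch Sizes

We return to problem (1) and show that the factor $\sqrt d$ cannot be improved, even for smooth functions and constant precision.

**Theorem 2.** There is a universal $c>0$ such that, for all $n\ge2$, $d\ge1$, $\kappa\ge2$ and $\epsilon\le\frac12$,

$$
K_{\mathrm{total}}(n,d,\kappa,\epsilon)\ge c\Big(n+\min\Big\{\sqrt{n\kappa},\ n\sqrt{d/\log(nd)}\Big\}\Big).
$$

The bound also holds if queries may return values of the proximal operators of the $f_i$.

*Proof.* See Appendix B. ∎

The hard instance is a chain of randomly rotated links, as in Woodworth & Srebro (2016). Each link is held by a single function, as in Han et al. (2024). To keep the links hidden in low dimension, we place them inside a convex body with hidden spikes. This adapts the wall function that Bubeck et al. (2019) introduced for parallel nonsmooth optimization.

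**Corollary 1.** Let $\Lambda=\log(nd\kappa/\epsilon)$. There is a universal $C$ such that, for $n\ge(d\Lambda)^C$,

$$
\frac1{C\sqrt\Lambda}\le\frac{K_{\mathrm{total}}(n,d,\kappa,\epsilon)}{n+\min\{\sqrt{n\kappa},\,n\sqrt d\}}\le C\Lambda^2 .
$$

*Proof.* The left inequality is Theorem 2. The bound $O((n+\sqrt{n\kappa})\Lambda)$ is given by accelerated variance reduction (Allen-Zhu, 2017; Lan et al., 2019).

For the remaining bound, spend one pass computing $D:=\|\nabla f(0)\|/\mu\ge\|w^*\|$. If $D=0$ we are done. Otherwise the functions

$$
x\mapsto\frac{f_i(Dx)-\langle\nabla f_i(0)-\nabla f(0),Dx\rangle}{2L_{\max}D^2}
$$

satisfy Assumption 1, and their average is $f(Dx)/(2L_{\max}D^2)$. Smoothness gives $f(0)-f^*\ge\mu^2D^2/(2L_{\max})$. It therefore suffices to apply Theorem 1 with precision $\epsilon/(4\kappa^2)$. ∎

**Remark 1 (Mini-batch size).** Suppose that each iteration evaluates a mini-batch of $b'$ gradients and is charged $b'$. Splitting the rounds of Theorem 1 into such mini-batches gives $O(n\sqrt d\,\Lambda^2/b'+(d\Lambda)^C)$ iterations. For $\kappa\ge nd$, the optimal total complexity is thus attained, up to logarithmic factors, for every $1\le b'\le n/(d\Lambda)^C$.

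## 5. Conclusions

We have determined, up to logarithmic factors, the optimal total complexity of finite sum minimization when the number of samples is a large polynomial in the dimension. The rate $n+\sqrt{n\kappa}$ is optimal until $\kappa\approx nd$. Past this point about $\sqrt d$ passes are necessary and sufficient.

These are results on the number of queries. The exponent $C$ produced by our proof is large, and we do not propose Algorithm 1 as a practical replacement for SAGA. The lower bound concerns general convex functions and does not apply to generalized linear models. The optimal complexity when $n$ is comparable to $d$ remains open, as do the exact logarithmic factors.

---

# Supplementary Material

## A. Proofs of the Upper Bound

In A.1 and A.3 the constants in $O(\cdot)$ are absolute and independent of $\alpha$. In A.4, $\alpha$ is fixed.

### A.1 Proof of Lemma 4

Let $w+\varrho\mathbb B$ be a ball in $\Omega$. Jensen's inequality gives

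$$
A(\theta)\ge\log\operatorname{vol}(\varrho\mathbb B)-\langle\theta,w\rangle.\tag{10}
$$

Also $\varphi_\beta(\theta)\ge\langle\theta,w\rangle+\varrho\|\theta\|-\beta\max_{\mathbb B}f$. So $A+\varphi_\beta$ is coercive and strictly convex, and it has a unique minimizer $\theta$. Optimality reads $m(\theta)\in\partial\varphi_\beta(\theta)$, which means that $m(\theta)$ attains the maximum defining $\varphi_\beta(\theta)$. Since $m(\theta)$ is interior to $\mathbb B$, we get $\theta\in\beta\,\partial f(m(\theta))$.

Let $\theta':=\theta^*(\beta')$ and $\theta'':=(\beta'/\beta)\theta$. By Lemma 1(a), $\|\theta''-\theta\|_\theta\le\alpha^2$. Lemma 1(b) then gives $\|m(\theta'')-m(\theta)\|^*_{\theta''}=O(\alpha^2)$.

We have $\theta''\in\beta'\partial f(m(\theta))$ and $\theta'\in\beta'\partial f(m(\theta'))$. Monotonicity of $\partial f$ gives $\langle\theta'-\theta'',m(\theta')-m(\theta)\rangle\ge0$. With $r:=\|\theta'-\theta''\|_{\theta''}$, it follows that

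$$
\frac{r^2}{1+r}\le\langle\theta'-\theta'',m(\theta'')-m(\theta')\rangle\le\langle\theta'-\theta'',m(\theta'')-m(\theta)\rangle\le r\cdot O(\alpha^2).
$$

Hence $r=O(\alpha^2)$. The norms $\|\cdot\|_\theta$ and $\|\cdot\|_{\theta''}$ agree within a factor $2$, so the triangle inequality completes the proof. ∎

### A.2 Proof of Lemma 5

Let $\bar C_i:=\mathbb B$ if $i$ is bad, and $\bar C_i:=C_i$ otherwise. Draw $i_1,\dots,i_{Q^4}$ independently of $q$, and put $\Omega_k:=\mathbb B\cap\bar C_{i_1}\cap\dots\cap\bar C_{i_k}$. Every $\Omega_k$ contains $w^\circ+\rho\mathbb B$, and $\Omega=\Omega_q$ on $\mathcal G$.

Let $A_k$ be the function $A$ of the body $\Omega_k$. Set $\Psi_k:=\min_\theta(A_k+\varphi_\beta)$. Denote the minimizer by $\vartheta_k$, and the corresponding tilted measure on $\Omega_k$ by $\pi_k$.

Taking $\theta=0$ gives $\Psi_0\le\log\operatorname{vol}(\mathbb B)-\beta f^*$. On the other hand, (10) and $\varphi_\beta(\theta)\ge\langle\theta,w^\circ\rangle-\beta f(w^\circ)$ give

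$$
\Psi_k\ge\log\operatorname{vol}(\rho\mathbb B)-\beta f^*-\beta\rho .
$$

Since $\beta\rho\le2$, we obtain $\Psi_0-\Psi_{Q^4}\le d\log(1/\rho)+2$.

Using $\vartheta_k$ as a candidate in the definition of $\Psi_{k+1}$,

$$
\Psi_{k+1}-\Psi_k\le A_{k+1}(\vartheta_k)-A_k(\vartheta_k)=\log\pi_k(\bar C_{i_{k+1}})\le-\pi_k(\mathbb B\setminus\bar C_{i_{k+1}}).
$$

The measure $\pi_k$ depends only on the fixed functions and on $i_1,\dots,i_k$. It is therefore independent of $i_{k+1}$. Taking expectations and summing over $k$ yields

$$
\frac1{Q^4}\sum_{k=0}^{Q^4-1}\mathbb E\Big[\frac1n\sum_{i=1}^n\pi_k(\mathbb B\setminus\bar C_i)\Big]\le\frac{d\log(1/\rho)+2}{Q^4}.
$$

The left side is the expectation at the random index $k=q$. Replacing $\bar C_i$ by $C_i$ in the inner sum adds at most the fraction of bad indices, which is at most $Q^{-5}$. ∎

### A.3 Proof of Lemma 6

Write $\theta,\theta^*,\beta,\Sigma$ for $\theta_t,\theta_t^*,\beta_t,\Sigma(\theta_t)$. By (5) and Lemma 1(d),

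$$
\hat m+\tfrac16S\,\mathbb B\subseteq\mathcal E_\theta\subseteq\Omega.\tag{11}
$$

In particular all $w_j$ lie in $\mathbb B$. On $\mathbb B$ the estimate (3) has norm at most $5$, so $\|\theta\|\le5\beta$. Since $\|S\|\le2$ and $\beta\le2Q^2/\epsilon$, we have $\|\hat s_j\|\le20\beta+1\le G$, and Lemma 3 applies.

Let $s_j:=S(\beta\nabla f(w_j)-\theta)+z_j$. By (8),

$$
\sum_j\lambda_j\langle s_j,z_j-z\rangle\le2\alpha^4\quad\text{for all }z\in Z.\tag{12}
$$

**The point on the path.** Let $z^*:=S^{-1}(m(\theta^*)-\hat m)$ and $e:=S(\theta^*-\theta)+z^*$. Then

$$
Se=(\hat\Sigma-\Sigma)(\theta^*-\theta)+\big[m(\theta^*)-m(\theta)+\Sigma(\theta^*-\theta)\big]+\big[m(\theta)-\hat m\big].
$$

By (5) and Lemma 1(b), each of the three terms is $O(\alpha^2)$ in the norm $\|\cdot\|^*_\theta$. Hence $\|e\|=O(\alpha^2)$ and $\|z^*\|=O(\alpha)$.

Next, $s_j-e=S(\beta\nabla f(w_j)-\theta^*)+z_j-z^*$ and $S(z_j-z^*)=w_j-m(\theta^*)$. Since $\theta^*\in\beta\,\partial f(m(\theta^*))$, monotonicity gives

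$$
\langle s_j-e,z_j-z^*\rangle\ge\|z_j-z^*\|^2.\tag{13}
$$

**The new tilt.** Let $\bar z:=\sum_j\lambda_jz_j$ and $\bar s:=\sum_j\lambda_js_j$. In (12) take $z=z^*-\bar s/(24\|\bar s\|)$, or $z=z^*$ if $\bar s=0$. This point lies in $Z$ for small $\alpha$. By (13) and Jensen's inequality,

$$
2\alpha^4\ge\|\bar z-z^*\|^2+\langle e,\bar z-z^*\rangle+\frac{\|\bar s\|}{24}\ge\frac12\|\bar z-z^*\|^2-\frac12\|e\|^2+\frac{\|\bar s\|}{24}.
$$

Thus $\|\bar z-z^*\|=O(\alpha^2)$ and $\|\bar s\|=O(\alpha^4)$.

Put $\theta':=\beta\sum_j\lambda_j\nabla f(w_j)$. Then

$$
S(\theta'-\theta^*)=\bar s-e-(\bar z-z^*)
$$

has norm $O(\alpha^2)$, and $\|S(\theta_{t+1}-\theta')\|\le\alpha^4$ by (8). Together with Lemma 4, this shows that $\theta^*$, $\theta'$, $\theta_{t+1}$ and $\theta^*_{t+1}$ are within $O(\alpha^2)$ of one another, and within $O(\alpha)$ of $\theta$, in the norm $\|\cdot\|_\theta$. By Lemma 1(b) the local norms at all these tilts agree within a factor $2$. Hence $\|\theta^*_{t+1}-\theta_{t+1}\|_{\theta_{t+1}}=O(\alpha^2)$, which is at most $\alpha$ for small $\alpha$.

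**The gap.** We have $\beta\nabla f(w_j)=\theta+S^{-1}(s_j-z_j)$ and $w_j-\hat m=Sz_j$. Therefore, for $w\in\Omega$,

$$
\beta\sum_j\lambda_j\langle\nabla f(w_j),w_j-w\rangle=\sum_j\lambda_j\langle s_j-z_j,z_j\rangle+\langle S\theta,\bar z\rangle+\langle\theta',\hat m-m(\theta')\rangle+\langle\theta',m(\theta')-w\rangle .
$$

The first term is at most $2\alpha^4$, by (12) with $z=0$. We have $\|\bar z\|=O(\alpha)$ and $\|\hat m-m(\theta')\|^*_{\theta'}=O(\alpha)$, so by Lemma 1(a) the second and third terms are $O(\alpha\sqrt d)$. The last term is at most $d$, again by Lemma 1(a). For small $\alpha$ the sum is at most $2d$. ∎

### A.4 Proof of Theorem 1

There are $\lceil\log(1/\epsilon)/\log Q\rceil=O(\Lambda/\log n)$ stages. Each has $O(\sqrt d\,\Lambda)$ steps. Each step has $J=O(\log n)$ probes and $M=O(d\Lambda)$ cuts.

We run Lemma 2 with $\delta:=c_1/(d^{3/2}\Lambda^3)$, for a small universal $c_1>0$. By coupling, we may treat each probe as an exact sample from $\nu_{\theta_t}$, at the cost of a failure probability $\delta$ per probe.

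**Correctness.** Initially $\Gamma(0)\le1$. Consider a stage that starts with $\Gamma(\tilde w)\le\Delta$. We list the ways in which it can fail. For each one, we bound the probability that it is the first failure to occur.

1. *The event $\mathcal G$ fails.* This has probability at most $1/Q$. On $\mathcal G$, instruction 2 finds a point at which all sampled residuals are at most $\tau/2+\rho$. On the ball of radius $\rho$ around it they are at most $\tau/2+3\rho\le\tau$, so this ball lies in $\Omega$.

2. *The estimates violate (5).* This has probability at most $\delta$ per step.

3. *Some $i\notin H$ has $\mathcal E_{\theta_t}\not\subseteq C_i$.* By Lemma 1(d), this has probability at most $n\cdot0.84^J\le1/n$ per step.

4. *We have $|H|>n/Q$.* At $t=0$, Lemma 4 gives $\|\theta_0^*-\theta_0\|_{\theta_0}\le\|\theta_0^*\|\le\beta_0=\alpha$. Until the first failure, Lemma 6 maintains $\|\theta_t^*-\theta_t\|_{\theta_t}\le\alpha$. By Lemma 1(c) and Jensen's inequality, the conditional expectation of $|H|/n$ is then at most
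$$
J\Big(\frac2n\sum_{i=1}^n\nu_{\theta_t^*}(\Omega\setminus C_i)\Big)^{1/2}.
$$
By Lemma 5 and the inequalities of Jensen and Markov, this failure has probability $O(J\sqrt{d\Lambda}/Q)$ per step.

5. *A cut violates (8).* For $i\notin H$, item 3 and (11) give $0\le g_i\le\tau$ on $\hat m+\frac16S\,\mathbb B$. Since $\|z_j\|\le\frac1{12}$, convexity gives $\|S\nabla g_i(w_j)\|\le12\tau$. We also have $\beta_t\tau\le4Q^7$ and $b\ge Q^{19}$. By (4) and Markov's inequality, the probability is at most $(48Q^7)^2/(\alpha^8Q^{19})=O(Q^{-5})$ per cut.

6. *The new anchor has $\Gamma>\Delta/Q$.* On $\mathcal G$ we have $w^\circ\in\Omega$. By (9) at step $T$,
$$
\sum_j\lambda_j\Gamma(w_j)\le\frac{2d}{\beta_T}+\rho\le\frac{3d\Delta}{Q^2}.
$$
Since $\Gamma\ge0$ on $\mathbb B$, Markov's inequality bounds the probability by $3d/Q$.

If $C_0$ is large enough, each of these probabilities is at most $\delta$. The whole run has $O(d^{3/2}\Lambda^3)$ such events, including the couplings. For small $c_1$, with probability at least $0.9$ none occurs. Then the algorithm does not abort, and its output satisfies $f(\tilde w)-f^*\le\Gamma(\tilde w)\le\epsilon$ by (6).

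**Cost.** The anchors and probes take

$$
O(\Lambda/\log n)\cdot O(\sqrt d\,\Lambda)\cdot O(n\log n)=O(n\sqrt d\,\Lambda^2)
$$

queries. The cuts of one step take at most $M(|H|+b)\le3Mn/Q\le n$ queries.

Since $\|\theta_t\|\le10Q^2/\epsilon$, instruction 2 and the calls to Lemma 2 evaluate the family $(g_{i_l})_{l\le q}$ at no more than $(d\Lambda)^{C_1}$ points in total. Here $C_1$ does not depend on $C_0$. For $C_0\ge C_1$ this takes at most $Q\cdot Q^4\le n$ queries.

Finally, all queries at the same point can be made in parallel, and the number of query points is polynomial in $d\Lambda$. ∎

## B. Proof of the Lower Bound

We first show that $K_{\mathrm{total}}\ge n/6$. Let every $f_i$ equal $\frac\mu2\|w\|^2$, and add $\pm\langle e_1,w\rangle$ to one of them, with the index and the sign uniformly random. An algorithm with $N$ queries touches that function with probability at most $N/n$. Otherwise its output $w$ is independent of the sign, and $f(w)\ge f(0)$ with probability at least $\frac12$. For $N<n/6$ the success probability is below $\frac23$.

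### B.1 The hard instance

Set

$$
\mu:=\frac1{\kappa-1},\qquad\gamma:=\sqrt{\frac{4\log(80nd^2)}d},\qquad\ell:=\Big\lfloor\frac1{20}\min\Big\{\frac1{\sqrt{n\mu}},\frac1{2\gamma}\Big\}\Big\rfloor,\qquad k:=20\ell .
$$

We will prove that $K_{\mathrm{total}}\ge n\ell/30$. Together with the bound $n/6$, this gives Theorem 2. We may assume $\ell\ge1$. Note that $n\mu k^2\le1$, $k\gamma\le\frac12$ and $k\le d/2$.

Let $v_0:=e_1$, and let $v_1,\dots,v_k$ be a uniformly random orthonormal family in $v_0^\perp$. Independently, let $i_1,\dots,i_k$ be independent and uniform in $[n]$. For $0\le j\le k$ define

$$
P^{j}:=\operatorname{conv}\big(\mathbb B\cup\{\pm v_l/\gamma:0\le l\le j\}\big),
$$

$$
P_i^{j}:=\big\{w\in P^{j}:\ \langle v_{l-1}-v_l,w\rangle\le2\gamma\ \text{ for all }1\le l\le j\text{ with }i_l=i\big\}.
$$

We call the inequality with index $l$ the *$l$-th link*. With $X:=2\gamma k$ and $a:=kX$, let

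$$
f_i(w):=\tfrac12\operatorname{dist}(w,P_i^k)^2+\tfrac\mu2\|w\|^2-\mu a\langle v_0,w\rangle .
$$

Each $f_i$ is $\mu$-strongly convex and $(1+\mu)$-smooth, so the condition number is $\kappa$. Also $f(0)=0$.

The value, gradient and proximal operator of $f_i$ can each be computed from the projection of one known point onto $P_i^k$. We may therefore assume that a query $(i,w)$ returns the projection of $w$ onto $P_i^k$.

### B.2 Good points reach far along the chain

**Lemma 7.** If $|\langle v_\ell,w\rangle|\le\gamma\|w\|$, then $f(w)-f^*>\frac12(f(0)-f^*)$.

*Proof.* The point $w^\natural:=\sum_{j=0}^k2\gamma(k-j)v_j$ satisfies every link. It is a nonnegative combination of the points $v_j/\gamma$ with total weight $\gamma^2k(k+1)\le1$. So it lies in every $P_i^k$. Since $\|w^\natural\|^2\le kX^2$ and $\langle v_0,w^\natural\rangle=X$, we have $f^*\le-\mu kX^2/2$.

Now let $w$ be as in the statement, and put $\sigma_l:=(\langle v_{l-1}-v_l,w\rangle-2\gamma)_+$. If $p$ is the projection of $w$ onto $P_i^k$ and $i_l=i$, then $\sigma_l\le|\langle v_{l-1}-v_l,w-p\rangle|$. By orthonormality,

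$$
\sum_{l:\,i_l=i}\sigma_l^2\le4\operatorname{dist}(w,P_i^k)^2 .
$$

Let $\sigma:=\sigma_1+\dots+\sigma_\ell$. Telescoping gives $\langle v_0,w\rangle\le\sigma+2\gamma\ell+\gamma\|w\|$. Therefore

$$
f(w)\ge\frac{\sigma^2}{8n\ell}+\frac\mu2\|w\|^2-\mu a\big(\sigma+2\gamma\ell+\gamma\|w\|\big)\ge-2n\ell\mu^2a^2-\frac{\mu a^2\gamma^2}2-2\mu a\gamma\ell .
$$

The right side equals $-\mu kX^2\,(2n\mu k\ell+k\gamma^2/2+\ell/k)$. The bracket is at most $3\ell/k+1/(8k)<\frac14$. Hence $f(w)>f^*/2$, which is the claim because $f(0)=0$. ∎

### B.3 Later links are invisible

Let $\Pi_j$ be the orthogonal projector onto $\{v_0,\dots,v_j\}^\perp$. Call $w$ *$j$-blind* if $|\langle v_l,w\rangle|\le\gamma\|\Pi_jw\|$ for all $l>j$.

**Lemma 8.** Let $j<k$, let $w$ be $j$-blind, and let $i\ne i_{j+1}$. Then $w$ has the same projection onto $P_i^j$ and onto $P_i^k$.

*Proof.* Let $p$ be the projection of $w$ onto $P_i^j$. This set is invariant under all orthogonal maps that fix $v_0,\dots,v_j$. By uniqueness of the projection, $\Pi_jp$ is a multiple of $\Pi_jw$. Also $\|\Pi_jp\|\le1$, because $p\in P^j$.

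It follows that $|\langle v_l,p\rangle|\le\gamma$ for $l>j$. So $p$ satisfies every link with index $l\ge j+2$. Link $j+1$ does not belong to function $i$. Thus $p\in P_i^k$.

The origin is interior to $P^j$ and satisfies every link strictly, so the sum rule for normal cones applies. It gives $w-p=y+y'$. Here $y$ is normal to $P^j$ at $p$, and $y'$ is a nonnegative combination of the normals of those links of $P_i^j$ that are active at $p$.

Since $\Pi_jy'=0$, the vector $\Pi_jy$ is a multiple of $\Pi_jw$. Hence for $l>j$,

$$
|\langle y,v_l/\gamma\rangle|\le\|y\|\le\langle y,p\rangle ,
$$

where the last step uses $\mathbb B\subseteq P^j$. So $y$ is also normal to $P^k$ at $p$. Therefore $w-p$ is normal to $P_i^k$ at $p$, and $p$ is the projection of $w$ onto $P_i^k$. ∎

### B.4 Proof of Theorem 2

Consider an algorithm with $N<n\ell/30$ queries, and fix its random seed. We run it against a simulated oracle that keeps a level $j$, initially $0$.

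On a query $(i,w)$, the oracle *tests* whether $i=i_{j+1}$. If so, it increases $j$ by one and tests again. It stops when a test fails or when $j=k$. It then returns the projection of $w$ onto $P_i^j$. Each query thus contains at most one failed test.

**The simulation is faithful.** Fix $i_1,\dots,i_k$. The event that a given query is answered at level $j$ is determined by $v_0,\dots,v_j$. On this event, so is the query point. Given these vectors, each $v_l$ with $l>j$ is uniform on the unit sphere of a space of dimension at least $d/2$.

By the spherical cap bound (Ball, 1997, Lemma 2.2), the query point fails to be $j$-blind with conditional probability at most $2ke^{-d\gamma^2/4}\le1/(40nd)$. The same holds for the output at the final level. Since $N+1\le nd$, all these points are blind at their levels with probability at least $39/40$. In that case, by Lemma 8 and induction, the simulated run coincides with the true run.

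**The level rises slowly.** Call a level *fast* if it is left within its first $\lfloor n/2\rfloor$ tests. Fix all the vectors $v_l$ and the indices $i_1,\dots,i_j$. Until level $j$ is left, the simulated answers do not depend on $i_{j+1},\dots,i_k$. The indices tested against $i_{j+1}$ therefore follow a predetermined list. So level $j$ is fast with probability at most $\frac12$.

By Markov's inequality, with probability at least $4/9$ fewer than $0.9\ell$ of the levels $0,\dots,\ell-1$ are fast. Leaving a level that is not fast takes at least $\lfloor n/2\rfloor\ge n/3$ failed tests. Reaching level $\ell$ would then take more than $n\ell/30>N$ queries, so the final level is below $\ell$.

**Conclusion.** With probability at least $\frac49-\frac1{40}>\frac13$, the true output $w$ is $j$-blind for some $j<\ell$. Then $|\langle v_\ell,w\rangle|\le\gamma\|w\|$, and the algorithm fails by Lemma 7. Averaging over the seed, some fixed instance makes the algorithm fail with probability greater than $\frac13$. ∎

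## C. Tools on Log-Concave Measures

*Proof of Lemma 1.*

(a) The first inequality says that $\operatorname{Var}_{\nu_\theta}\langle\theta,w\rangle\le d$. This is the sharp bound on the parameter of the entropic barrier (Chewi, 2021). It implies that $s\mapsto\langle\theta,m(s\theta)\rangle$ has derivative at least $-d/s^2$. This function tends to $\min_{w\in\Omega}\langle\theta,w\rangle$ as $s\to\infty$. Integrating over $s\ge1$ gives the second inequality, which is due to Kalai & Vempala (2006).

(b) Bubeck & Eldan (2015) prove that $A$ is self-concordant, that is, $|D^3A(\theta)[\xi,\xi,\xi]|\le2\|\xi\|_\theta^3$. The first two inequalities hold for every such function (Nesterov, 2004, Section 4.1). Integrating the Hessian bound along the segment $[\theta,\theta']$ bounds the last quantity by $r^2/(1-r)\le2r^2$.

(c) By the Hessian bound in (b),

$$
\int\Big(\frac{d\nu_\theta}{d\nu_{\theta'}}\Big)^2d\nu_{\theta'}=e^{A(2\theta-\theta')-2A(\theta)+A(\theta')}\le e^{r^2/(1-r)^2}\le2 .
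$$

The claim follows from the Cauchy–Schwarz inequality.

(d) There is a closed halfspace that is disjoint from $C$ and contains a point of $\mathcal E_\theta$. Its measure is at least $\mathbb P(Y\ge\frac15)$, where $Y$ is a one-dimensional marginal of $\nu_\theta$, normalized to have mean $0$ and variance $1$. Since $Y$ is log-concave, $\mathbb P(Y\ge0)\ge1/e$ and its density is at most $1$ (Lovász & Vempala, 2007, Lemmas 5.4 and 5.5). The halfspace therefore has measure at least $1/e-\frac15>0.16$. ∎

*Proof of Lemma 2.* Part (a) is the sampling theorem for exponential densities on a convex body given by a membership oracle (Kalai & Vempala, 2006; Lovász & Vempala, 2006).

For part (b), normalized marginals of a log-concave measure have bounded fourth moments. By Chebyshev's inequality, the empirical mean and covariance of $O(d^2/(\alpha^4\delta))$ exact samples satisfy (5) with probability at least $1-\delta/2$. We draw these samples by part (a), with total variation errors that sum to at most $\delta/2$. ∎
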